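\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=black]{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\bp}{\bar\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Pf}{\operatorname{Pf}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\sk}[2]{\langle #1,#2\rangle_{\mathrm{s}}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
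\newtheorem*{def*}{Definition}
\newtheorem*{egs*}{Examples}
\theoremstyle{remark}
\newtheorem*{rmk*}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Symplectic ensembles at hard edges, corners and singularities]{Universality of planar symplectic ensembles at hard edges, corners and spectral singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study planar symplectic ensembles with a general potential, confined to a general domain, near the singular points of the spectrum on the real axis. Where a smooth wall carrying a macroscopic charge meets the axis, we prove that the local statistics are given by a universal Pfaffian point process. At a corner of the wall we find a new family of universality classes, indexed by the opening angle, and compute their kernels by a Wiener--Hopf factorisation. We also prove universality at point charges and at isolated zeros and blow-ups of the density in the bulk. Results of this kind were known only for exactly solvable weights. The proofs use no skew-orthogonal polynomial asymptotics. They rest on a commutator identity which bounds the Pfaffian kernel of an arbitrary weight by a determinantal one.
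\end{abstract}

\maketitle

\section{Introduction and main results}

Are the local statistics of a planar symplectic ensemble determined by what the model looks like near a single point? The ensembles in question go back to Ginibre \cite{Gin}. They are the point processes with joint distribution
\begin{equation}\label{Gibbs}
d\mathbf{P}_N(\boldsymbol\zeta)=\frac1{Z_N}\prod_{j>k}|\zeta_j-\zeta_k|^2|\zeta_j-\bar\zeta_k|^2\prod_{j=1}^N|\zeta_j-\bar\zeta_j|^2\,h(\zeta_j)e^{-NQ(\zeta_j)}\mathbf 1_\Sigma(\zeta_j)\,dA(\zeta_j),
\end{equation}
where $dA=d^2\zeta/\pi$. For $Q=|\zeta|^2$, $h=1$ and $\Sigma=\C$ this is the eigenvalue law of a Gaussian quaternion matrix. In general $Q$ is an external potential, $\partial\Sigma$ is a hard wall, and the factor $h$ accounts for fixed charges.

On the macroscopic scale the answer comes from potential theory: the particles follow an equilibrium measure \cite{BC,ST}. A wall that cuts into the droplet collects a positive fraction of them, and the behaviour of this surface charge near a corner was found by Charlier and Lenells \cite{CL}.

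On the microscopic scale the symplectic symmetry is felt along the real axis. The real bulk and the real soft edge of the symplectic Ginibre ensemble were treated in \cite{Kan,ABK}. Byun and Ebke \cite{BE} obtained the same limits for the elliptic ensemble from a Christoffel--Darboux identity for skew-orthogonal Hermite polynomials. Identities of this type have since been applied to further solvable models \cite{BF,BN,AAL}.

Other limits appear at singular points. At a real point of a hard wall they were computed by Byun, Ebke and Seo \cite{BES} for the Ginibre ensemble confined to a centred disc, and by Khoruzhenko and Lysychkin \cite{KL} for truncated symplectic unitary matrices. Akemann, Byun and Kang \cite{ABK} studied the origin for the weight $|\zeta|^{2c}e^{-N|\zeta|^{2\lambda}}$. These three weights are rotation invariant.

For the determinantal counterpart of \eqref{Gibbs}, general potentials can be handled in the bulk \cite{AHM}, at the edge \cite{HW,CW} and at bulk singularities \cite{AS,AKS}. See also \cite{Seo,ACC} for radial walls inside the droplet and \cite{JV} for the free energy of domains with corners. In the symplectic class, every local limit known to us starts from explicit skew-orthogonal polynomials, for which there is no general asymptotic theory (see \cite{AEP} and the discussion in \cite{BN}). In this paper we avoid these polynomials. We prove that the limits of \cite{BES,KL,ABK} at singular points are universal, and we determine the limits at corners, for which we know of no solvable model.

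\medskip

We now describe the setting. Write $\Delta=\partial\bp$ and $\jb z=(1+|z|^2)^{1/2}$. \emph{Symmetric} means invariant under complex conjugation, and an entire function is \emph{real} if it is real on $\R$. Throughout, $\Sigma$, $Q$ and $h$ are symmetric and satisfy the following.
\begin{itemize}
\item $\Sigma$ is the closure of an open set with locally Lipschitz boundary; $\Sigma=\C$ is allowed.
\item $Q$ is locally H\"older continuous on $\Sigma$, and $\liminf_{\zeta\to\infty}Q(\zeta)/\log|\zeta|>4$ if $\Sigma$ is unbounded.
\item $h\ge0$, $\log h$ is locally integrable in the interior of $\Sigma$, and $\int_\Sigma \jb\zeta^{-m}h\,dA<\infty$ for some $m$.
\end{itemize}
Let $\sigma$ be the probability measure on $\Sigma$ minimising $\iint\log\frac1{|\zeta-\eta|}\,d\sigma\,d\sigma+\frac12\int Q\,d\sigma$, and let $S$ be its support, the droplet. By \cite[Chapter I]{ST}, $S$ is compact, and for a suitable constant the function
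\[
U(\zeta)=4\int\log|\zeta-\eta|\,d\sigma(\eta)+\text{const}
\]
is continuous on $\C$, with $U\le Q$ on $\Sigma$ and $U=Q$ on $S$. Nothing is assumed about the topology of $S$ or the regularity of $\partial S$. The remaining hypotheses concern a neighbourhood of one point $p\in\R$.

\begin{def*}
A real interior point $p$ of $S$ is a \emph{spectral singularity} if $h(\zeta)=(1+o(1))|\zeta-p|^a$ as $\zeta\to p$ for some $a>-2$, and if for some real polynomial $H$ the function $Q-\re H$ is $C^1$ on a punctured neighbourhood of $p$, with
\[
(Q-\re H)(p+\zeta)=Q_0(\zeta)+o(|\zeta|^{2\lambda}),\qquad \nabla(Q-\re H)(p+\zeta)=\OO(|\zeta|^{2\lambda-1}).
\]
Here $Q_0$ is symmetric, homogeneous of degree $2\lambda>0$, and $C^2$ with $\Delta Q_0>0$ on $\C\setminus\{0\}$. We put $r_N=N^{-1/(2\lambda)}$.
\end{def*}

At a real point of the wall we may assume, after the reflection $\zeta\mapsto-\zeta$, that $\Sigma$ lies to the left.

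\begin{def*}
A real point $p\in\partial\Sigma$ is a \emph{wall point} of exterior angle $\alpha\pi$, $\frac12<\alpha<2$, if the following hold.
\begin{itemize}
\item Near $p$ we have $\Sigma=\{p+x+iy: x\le\varpi(|y|)\}$, where $\varpi\in C^2[0,\delta]$, $\varpi(0)=0$, and the tangent cone of $\Sigma$ at $p$ is the wedge
\[
W=\{-re^{i\theta}:r\ge0,\ |\theta|\le\theta_0\},\qquad \theta_0=\pi-\tfrac{\alpha\pi}2 .
\]
\item $Q$ is $C^2$ near $p$, and $h(\zeta)=(1+o(1))\dist(\zeta,\partial\Sigma)^a$ as $\zeta\to p$ for some $a>-1$.
\item $U=Q$ on $\partial\Sigma$ near $p$. If $\alpha<1$, then $U=Q$ on $\Sigma$ near $p$.
\end{itemize}
In this case we put $H(\zeta)=Q(p)+\partial_xQ(p)(\zeta-p)$.
\end{def*}

\begin{lem}\label{Lem_expansion}
At a wall point there are constants $A\ge B\ge0$, with $B=0$ if $\alpha\neq1$, such that
\begin{equation}\label{expansion}
(U-\re H)(p+\zeta)=o(|\zeta|^{1/\alpha})+\begin{cases}A\re\zeta^{1/\alpha},&\zeta\notin W,\\ B\re\zeta,&\zeta\in W,\end{cases}\qquad(\zeta\to0).
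\end{equation}
Moreover $\rho^{-1/\alpha}\sigma(\D(p,\rho))\to(A-B)/(4\pi)$ as $\rho\to0$.
\end{lem}

We call the wall point \emph{charged} if $A>B$, and we then put
\[
r_N=\Big(\frac2{AN}\Big)^{\alpha},\qquad b=\frac BA\in[0,1).
\]
The case $b>0$ occurs when the potential presses the particles against a smooth wall, so that near $p$ the droplet consists of the wall alone.

In both settings we rescale by $z_j=(\zeta_j-p)/r_N$. With $\zeta=p+r_Nz$, set
\begin{equation}\label{rescaled}
\begin{gathered}
Q_N(z)=N(Q-\re H)(\zeta),\qquad U_N(z)=N(U-\re H)(\zeta),\qquad H_N(z)=-\tfrac N2H(\zeta),\\
d\mu_N=h_N\,dA,\qquad h_N(z)=r_N^{-a}h(\zeta)e^{-Q_N(z)}\mathbf 1_\Sigma(\zeta).
\end{gathered}
\end{equation}
Let $\calP_N$ be the space of functions $e^{H_N}P$ with $P$ a polynomial of degree less than $2N$. For large $N$ it carries the non-degenerate skew-symmetric form
\begin{equation}\label{skew}
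\sk fg=2\int f(z)g(\bar z)(z-\bar z)\,d\mu_N(z).
\end{equation}
The \emph{pre-kernel} $\kappa_N\in\calP_N\otimes\calP_N$ is the reproducing kernel of this form:
\begin{equation}\label{reproducing}
\sk f{\kappa_N(\cdot,w)}=f(w),\qquad f\in\calP_N .
\end{equation}
It is antisymmetric and real on $\R^2$. Expanded in skew-orthogonal polynomials, it is the kernel of \cite{Kan} multiplied by $e^{H_N(z)+H_N(w)}$. Hence the correlation functions of the rescaled process with respect to $dA$ are
\begin{equation}\label{Pfaffian}
R_{N,k}(z_1,\dots,z_k)=\prod_{j=1}^k(\bar z_j-z_j)h_N(z_j)\,\Pf\begin{bmatrix}\kappa_N(z_j,z_l)&\kappa_N(z_j,\bar z_l)\\ \kappa_N(\bar z_j,z_l)&\kappa_N(\bar z_j,\bar z_l)\end{bmatrix}_{j,l=1}^k .
\end{equation}

Our first result compares $\kappa_N$ with a determinantal kernel. Put
\begin{equation}\label{norm}
\|f\|^2=\int|f(z)|^2|z-\bar z|^2\,d\mu_N(z),\qquad K_N(z)=\sup\{|f(z)|^2:f\in\calP_N,\ \|f\|\le1\}.
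\end{equation}
Thus $K_N$ is the diagonal of the kernel of a random normal matrix ensemble with $2N$ points.

\begin{prop}\label{Prop_bound}
Let $H_N$ be any real polynomial, and let $\mu_N$ be any symmetric measure whose support has infinitely many non-real points and for which $\calP_N\subset L^2(\jb z^2\mu_N)$. For $x\in\R$ put $\ell_{N,x}(z)=\kappa_N(z,x)/(z-x)$. Then
\[
\|\ell_{N,x}\|^2=\ell_{N,x}(x)\le K_N(x),\qquad |\kappa_N(z,x)|\le|z-x|\sqrt{K_N(z)K_N(x)}\quad(z\in\C).
\]
\end{prop}

\begin{rmk*}
The Christoffel--Darboux identity of \cite{BE} also relates $\kappa_N$ to a determinantal kernel with $2N$ points, but it depends on the Hermite recurrence. Proposition~\ref{Prop_bound} gives only an inequality, and in return it holds for every weight.
\end{rmk*}

To state the limit at a corner we need one special function. Let $\gamma=(a+3)/2$ and $\omega(\theta)=\dist(-e^{i\theta},\partial W)^a$, and define
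\begin{equation}\label{symbol}
\calM(s)=\frac1s\int_{-\theta_0}^{\theta_0}\sin(2\theta s)\sin\theta\,\omega(\theta)\,d\theta,\qquad
\mathfrak m(\xi)=\calM(i\xi)\,|\Gamma(\gamma+i\xi)|^2\,\frac{\cosh\pi\alpha\xi}{\cosh\pi\xi}.
\end{equation}
For real $\xi$ we have $\calM(i\xi)\asymp\jb\xi^{-a-2}e^{2\theta_0|\xi|}$. By Stirling's formula, the smooth even function $\mathfrak m$ therefore lies between two positive constants. For $\re s>0$ and $z\in\C$ put
\begin{equation}\label{Psi}
\Psi(s)=\frac{\Gamma(s+\frac12)}{\Gamma(\alpha s+\frac12)}\exp\Big(-\frac s{2\pi}\int_\R\frac{\log\mathfrak m(\xi)}{s^2+\xi^2}\,d\xi\Big),\qquad E(z)=\sum_{n=0}^\infty\Psi(\gamma+n)\frac{z^n}{n!}.
\end{equation}
The function $E$ is entire of order $1/\alpha$, and it depends only on $\alpha$ and $a$.

\begin{thm}\label{Thm_main}
Let $p\in\R$ be a charged wall point or a spectral singularity. As $N\to\infty$, we have $h_N\to h_\infty$ in $L^1_{\mathrm{loc}}$ and $\kappa_N\to\kappa$ uniformly on compact subsets of $\C^2$, with the following limits.
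\begin{itemize}
\item \textbf{\textup{(The real hard edge)}} If $\alpha=1$, then $h_\infty(z)=|\re z|^a\mathbf 1_{\{\re z<0\}}$ and
\begin{equation}\label{kappa hard}
\kappa(z,w)=\frac{2^{a-3}}{\Gamma(a+1)}\int_b^1\!\!\int_b^1\sgn(s-t)\,(st)^{\frac{a+1}2}e^{sz+tw}\,ds\,dt .
\end{equation}
\item \textbf{\textup{(The real corner)}} If $\alpha\ne1$, then $h_\infty(z)=\dist(z,\partial W)^a\mathbf 1_W(z)$ and
\begin{equation}\label{kappa corner}
\kappa(z,w)=\frac\pi8\int_0^1\!\!\int_0^1\sgn(s-t)\,(st)^{\frac{a+1}2}E(sz)E(tw)\,ds\,dt .
\end{equation}
\item \textbf{\textup{(The spectral singularity)}} Here $h_\infty(z)=|z|^ae^{-Q_0(z)}$, and $\kappa$ depends only on $Q_0$ and $a$. If $Q_0=|z|^{2\lambda}$, then with $c_k=\frac1\lambda\Gamma(\frac{2k+2+a}{2\lambda})$,
\begin{equation}\label{kappa ML}
\kappa(z,w)=\sum_{0\le l\le k}\frac{z^{2k+1}w^{2l}-w^{2k+1}z^{2l}}{2c_{2k+1}}\prod_{j=l+1}^k\frac{c_{2j}}{c_{2j-1}} .
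\end{equation}
\end{itemize}
In each case the rescaled process converges in law to the Pfaffian process given by \eqref{Pfaffian} with $(h_\infty,\kappa)$ in place of $(h_N,\kappa_N)$.
\end{thm}

Up to a dilation, \eqref{kappa hard} is the kernel of \cite{BES} when $a=b=0$, and that of \cite{KL} when $b=0$ and $a$ is an odd integer. The kernel \eqref{kappa ML} is the Mittag-Leffler kernel of \cite{ABK}. The definition of a spectral singularity includes every real bulk point near which $Q$ is $C^2$ and $\Delta Q>0$, and there one recovers the error function kernel of \cite{Kan,BE}. For general $Q_0$ the limit is characterised in Subsection~\ref{Subsec_locality}. The kernels \eqref{kappa corner} appear to be new.

\begin{egs*}
The conditions on $U$ at a wall point hold automatically in two basic situations.

(i) Let $Q=0$, let $\Sigma$ be compact, and let $p$ lie on its outer boundary. Then $U/4$ is the Green function with pole at infinity, extended by zero.

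(ii) Let $Q$ be $C^2$ on $\C$, for instance the elliptic potential of \cite{BE}. Condition the ensemble to have no particle in a symmetric Lipschitz domain $G$ whose closure lies in the interior of the droplet, with $\Delta Q>0$ on $G$. Then $\Sigma=\C\setminus G$, and $U$ is obtained from the unconditioned one by harmonic replacement in $G$.

In both cases, near $p$, the function $U-Q$ vanishes on $\Sigma$ and is positive and superharmonic off $\Sigma$. Hopf's lemma, applied in the conformal coordinate \eqref{conformal}, gives $A>0=B$. So Theorem~\ref{Thm_main} applies with $b=0$ whenever the wall and $h$ have the required form at $p$.
\end{egs*}

\begin{rmk*}
The kernels \eqref{kappa hard} and \eqref{kappa corner} can be written as $\int_b^1(f_wf_z'-f_zf_w')(u)\,du$. For \eqref{kappa corner} take $f_z(u)=\sqrt{\pi/8}\int_0^ut^{(a+1)/2}E(tz)\,dt$, and similarly for \eqref{kappa hard}. For charged walls, this answers the question in \cite{BES} whether the Wronskian structure persists for general potentials.

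The bound $\alpha>\frac12$ is natural. At a sharper corner of a hole the surface charge no longer dominates the bulk charge by a power of the radius \cite{CL}, so the scale changes. We do not treat such corners, soft edges or non-real points, and we obtain no rates of convergence.
\end{rmk*}

\subsection*{Organisation of the paper}
In Section~\ref{Sec_locality} we prove Proposition~\ref{Prop_bound} and deduce a convergence criterion for arbitrary weights (Theorem~\ref{Thm_locality}). In Section~\ref{Sec_asymptotics} we verify the criterion, solve the limiting equation and prove Theorem~\ref{Thm_main}. Appendix~\ref{Appendix} contains the potential theoretic estimates, including Lemma~\ref{Lem_expansion}. The letters $C,c$ denote positive constants independent of $N$.

\section{A commutator identity and the locality principle}\label{Sec_locality}

In this section $\mu_N$ and $H_N$ are arbitrary, as in Proposition~\ref{Prop_bound}.

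\subsection{Bounds for the pre-kernel}

The form \eqref{skew} has no sign, but its commutator with multiplication by $z$ does. Let $v$ be a real entire function and $x\in\R$. Then $v(z)v(\bar z)=|v(z)|^2$ is symmetric, and the symmetric part of $2(\bar z-x)(z-\bar z)$ is $|z-\bar z|^2$. Hence
\begin{equation}\label{commutator}
\sk v{(z-x)v}=\|v\|^2
\end{equation}
whenever the left side converges absolutely. We use this identity much as positive commutators are used in spectral theory \cite{Mou}.

\begin{proof}[Proof of Proposition~\ref{Prop_bound}]
Since $\kappa_N(x,x)=0$, the function $\ell=\ell_{N,x}$ is a real element of $\calP_N$. By \eqref{commutator} and \eqref{reproducing},
\[
\|\ell\|^2=\sk\ell{\kappa_N(\cdot,x)}=\ell(x)\le\sqrt{K_N(x)}\,\|\ell\| .
\]
Thus $\|\ell\|^2\le K_N(x)$, and $|\ell(z)|^2\le K_N(z)\|\ell\|^2\le K_N(z)K_N(x)$.
\end{proof}

The restriction to real $x$ is removed by Bernstein's argument for separately analytic functions, cf.\ \cite{Sic}.

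\begin{lem}\label{Lem_normal}
If $(K_N)$ is locally bounded on $\C$, then $(\kappa_N)$ is locally bounded on $\C^2$.
\end{lem}

\begin{proof}
Expand $\kappa_N(z,w)=\sum a_{jk}T_j(z)T_k(w)$ in Chebyshev polynomials. For $\rho>1$ let $\mathcal E_\rho$ be the filled ellipse with foci $\pm1$ and sum of semi-axes $\rho$. By Proposition~\ref{Prop_bound}, $|\kappa_N|\le C_\rho$ on $\mathcal E_\rho\times[-1,1]$, so $|a_{jk}|\le4C_\rho\rho^{-j}$. Since $a_{jk}=-a_{kj}$, this gives $|a_{jk}|\le4C_\rho\rho^{-(j+k)/2}$. On $\mathcal E_{\rho^{1/4}}$ we have $|T_j|\le\rho^{j/4}$. Hence $\kappa_N$ is bounded uniformly in $N$ on $\mathcal E_{\rho^{1/4}}\times\mathcal E_{\rho^{1/4}}$, and $\rho$ is arbitrary.
\end{proof}

\subsection{Derivation of the limiting equation}\label{Subsec_locality}

We identify the limits of $\kappa_N$ by their reproducing property. For determinantal ensembles, normal families and spaces of entire functions were used in this way in \cite{Lub,AKM,CW}. We assume that there are functions $U_N$ and an integer $m\ge1$ with the following properties, for $N$ large.
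\begin{itemize}
\item[(A)] $U_N$ is continuous and subharmonic on $\C$, and $U_N-2\re H_N-4N\log\jb z$ is bounded above for each $N$. Moreover $U_N\to U_\infty$ locally uniformly, and $\Delta U_\infty$ has infinite mass.
\item[(B)] $\mu_N\to\mu$ vaguely, and $\sup_N\int e^{U_N^*}\jb z^{-m}d\mu_N<\infty$, where $U_N^*(z)=\sup_{\D(z,\jb z^{-m})}U_N$.
\item[(C)] There is a constant $C$ such that, on any given compact set, $K_N\le C\jb z^me^{U_\infty}$ for all large $N$.
\end{itemize}
For $k\in\mathbb Z$ let $\calS_k$ be the space of entire functions $f$ for which $|f|\jb z^ke^{-U_\infty/2}$ is bounded. For limiting objects, \eqref{skew} and $\|\cdot\|$ are taken with respect to $\mu$. Put
\[
\calH=\Big\{v\in\bigcup_k\calS_k:\ v\text{ is real and }\|v\|<\infty\Big\}.
\]
By (A) and (B), $\int e^{U_\infty}\jb z^{-m}d\mu<\infty$. So $\sk f{(z-x)v}$ converges absolutely for $v\in\calH$ and $f\in\calS_k$ with $k>m$.

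We call an entire antisymmetric function $\kappa$ on $\C^2$ a \emph{skew kernel} of $(\mu,U_\infty)$ if, for some $k>m$ and every $x\in\R$,
\begin{equation}\label{limit equation}
\frac{\kappa(\cdot,x)}{\cdot-x}\in\calH,\qquad\sk f{\kappa(\cdot,x)}=f(x)\quad(f\in\calS_k).
\end{equation}
The last condition involves only the limiting data.
\begin{itemize}
\item[(D)] If $v\in\calH$, $k>m$ and $\sk f{zv}=0$ for all $f\in\calS_k$, then $v=0$.
\end{itemize}
By \eqref{commutator}, this holds if $v$ itself can be approximated well enough by test functions.

\begin{thm}\label{Thm_locality}
Under \textup{(A)--(C)}, the sequence $(\kappa_N)$ is a normal family and each of its limit points is a skew kernel of $(\mu,U_\infty)$. If \textup{(D)} also holds, there is exactly one skew kernel, and $\kappa_N$ converges to it locally uniformly on $\C^2$.
\end{thm}

We shall use H\"ormander's estimate \cite[Section 4.4]{Hor} in the following form. Let $\psi$ and $\varrho\ge0$ be continuous on $\C$ with $\Delta\psi\ge\varrho$ as distributions, and let $\phi$ be smooth with compact support in $\{\varrho>0\}$. Then there is a function $g$ with
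\begin{equation}\label{Hormander}
\bp g=\phi,\qquad\int|g|^2e^{-\psi}\,dA\le\int|\phi|^2\varrho^{-1}e^{-\psi}\,dA .
\end{equation}
Fix a smooth radial function $0\le\chi\le1$ equal to $1$ on $\D(0,1)$ and supported in $\D(0,2)$, and let $\chi_R=\chi(\cdot/R)$.

\begin{lem}\label{Lem_approx}
Assume \textup{(A)} and \textup{(B)}. For $f\in\calS_{2m+5}$ there are $f_N\in\calP_N$ such that $f_N\to f$ locally uniformly and $\int|f_N|^2\jb z^4d\mu_N\le C$.
\end{lem}

\begin{proof}
Let $k=2m+2$. We gain decay by removing a fixed amount of Riesz mass from $U_N$. Choose $R_0$ with $\int\chi_{R_0}\Delta U_\infty\,dA>k+1$. For large $N$ there is $t_N\in(0,1)$ such that $d\nu_N=t_N\chi_{R_0}\Delta U_N\,dA$ has mass $k+1$. Let $V_N(z)=\int\log|z-w|^2d\nu_N(w)$.

The functions $U_N$ are continuous and uniformly bounded on $\D(0,4R_0)$. By the Riesz decomposition, so are the Green potentials of their Riesz measures in this disc. Hence $V_N$ is continuous and $V_N=2(k+1)\log\jb z+\OO(1)$, uniformly in $N$ and $z$. The weight $\psi_N=U_N-V_N+2\log\jb z$ therefore satisfies
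\[
\Delta\psi_N\ge\jb z^{-4},\qquad e^{-\psi_N}\asymp\jb z^{2k}e^{-U_N}.
\]
Let $R=R_N\to\infty$ so slowly that $|U_N-U_\infty|\le1$ on $\D(0,2R)$. By \eqref{Hormander} there is $g_N$ with $\bp g_N=f\,\bp\chi_R$ and
\[
\int|g_N|^2\jb z^{2k}e^{-U_N}dA\le C\int_{R\le|z|\le2R}|f|^2\jb z^{2k+2}e^{-U_\infty}dA\le CR^{-2}.
\]
So $f_N=\chi_Rf-g_N$ is entire, $f_N\to f$ locally uniformly, and $\int|f_N|^2\jb z^{2k}e^{-U_N}dA\le C$. By the growth condition in (A), $e^{-H_N}f_N$ is a polynomial of degree less than $2N$. The mean value inequality on $\D(z,\jb z^{-m})$ gives $|f_N(z)|^2\le C\jb z^{2m-2k}e^{U_N^*(z)}$, and (B) gives the integral bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm_locality}]
Normality follows from (C) and Lemma~\ref{Lem_normal}. Suppose that $\kappa_N\to\kappa$ along a subsequence, and let $x\in\R$. Then $\ell_{N,x}\to\ell_x=\kappa(\cdot,x)/(\cdot-x)$ locally uniformly. Proposition~\ref{Prop_bound} and (C) give $|\ell_x|^2\le C\jb z^me^{U_\infty}$ and $\|\ell_{N,x}\|\le C$. By vague convergence $\|\ell_x\|\le C$, so $\ell_x\in\calH$.

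Let $f$ and $f_N$ be as in Lemma~\ref{Lem_approx}. By \eqref{reproducing},
\[
f_N(x)=2\int f_N(z)(\bar z-x)\,\ell_{N,x}(\bar z)(z-\bar z)\,d\mu_N(z).
\]
By the Cauchy--Schwarz inequality, the integral of the modulus over $|z|>R$ is at most $C/R$, uniformly in $N$. We insert $\chi_R$, let $N\to\infty$ and then let $R\to\infty$. This gives \eqref{limit equation}.

Now assume (D), and let $\delta$ be the difference of two skew kernels. Then $\delta(\cdot,0)=zv$ with $v$ as in (D), so $\delta(\cdot,0)=0$. By antisymmetry, $\delta(0,x)=0$ for every real $x$. Hence $v=\delta(\cdot,x)/z$ is entire. It belongs to $\calH$, because $\delta(\cdot,x)/(\cdot-x)$ does. Applying (D) again gives $\delta(\cdot,x)=0$ for all real $x$, and so $\delta=0$.
\end{proof}

\section{Asymptotic analysis at the singular points}\label{Sec_asymptotics}

\subsection{The rescaled weights}

We return to the data \eqref{rescaled} at a charged wall point or a spectral singularity. Let $h_\infty$ be as in Theorem~\ref{Thm_main} and put $d\mu=h_\infty\,dA$. At a spectral singularity let $U_\infty=Q_0$. At a wall point let
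\[
U_\infty(z)=2\re z^{1/\alpha}\quad(z\notin W),\qquad U_\infty(z)=2b\re z\quad(z\in W).
\]
The proof of Theorem~\ref{Thm_main} has three parts.
\begin{itemize}
\item Conditions (A) and (B) follow from potential theory (Lemma~\ref{Lem_weights}).
\item Conditions (C) and (D) are checked separately in the bulk and at the wall (Lemmas~\ref{Lem_bulk}, \ref{Lem_wall C} and \ref{Lem_wall D}).
\item The functions \eqref{kappa hard} and \eqref{kappa corner} are shown to solve \eqref{limit equation} (Lemmas~\ref{Lem_flat} and \ref{Lem_corner}).
\end{itemize}

\begin{lem}\label{Lem_weights}
We have $h_N\to h_\infty$ in $L^1_{\mathrm{loc}}$, and \textup{(A)} and \textup{(B)} hold for all large $m$. Moreover,
\begin{equation}\label{rough}
K_N\le e^{U_N+o(N)}\qquad\text{uniformly on }\C.
\end{equation}
\end{lem}

This is proved in Appendix~\ref{App_weights}. We also need an elementary local bound. Let $f$ be holomorphic on $\D(z,\rho)$, let $\varrho\ge0$ have an integrable logarithm there, and write $\mathrm{av}$ for the mean over this disc. Subharmonicity of $\log|f|$ and Jensen's inequality give
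\begin{equation}\label{Jensen}
|f(z)|^2\le e^{-\mathrm{av}\log\varrho}\,\mathrm{av}(|f|^2\varrho).
\end{equation}
For $\varrho(w)=|w-\bar w|^2$ we have $\mathrm{av}\log\varrho\ge\log\rho^2-C$ for every centre $z$. Therefore
\begin{equation}\label{local}
|f(z)|^2\le C\rho^{-4}\int_{\D(z,\rho)}|f(w)|^2|w-\bar w|^2\,dA(w).
\end{equation}

\subsection{At a spectral singularity}

\begin{lem}\label{Lem_bulk}
At a spectral singularity, \textup{(C)} and \textup{(D)} hold for large $m$.
\end{lem}

\begin{proof}
For large $|z|$ put $\rho=|z|^{1-\lambda}\le|z|/2$. On $\D(z,\rho)$ the function $Q_0$ differs by $\OO(1)$ from the real part of a complex affine function. Hence \eqref{local} gives, for every entire $f$,
\begin{equation}\label{local bulk}
|f(z)|^2h_\infty(z)\le C\rho^{-4}\int_{\D(z,\rho)}|f(w)|^2|w-\bar w|^2\,d\mu(w).
\end{equation}
On any compact set we have $h_N\ge h_\infty/2$ for large $N$. So (C) follows from \eqref{local bulk} for large $|z|$, and from the maximum principle for the remaining $z$.

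Let $v$ and $k$ be as in (D). Integrating \eqref{local bulk} over an annulus gives
\begin{equation}\label{tail}
\int_{R\le|z|\le2R}|v|^2|z|^{2-2\lambda}\,d\mu\le C\int_{|z|\ge R/2}|v|^2|z-\bar z|^2\,d\mu\longrightarrow0\qquad(R\to\infty).
\end{equation}
Let $\nu$ be the probability measure proportional to $\mathbf 1_{\D(0,1)}\Delta Q_0\,dA$, and let $V(z)=\int\log|z-w|^2d\nu(w)$. Then $V$ is continuous and $V=2\log\jb z+\OO(1)$. By homogeneity, $\Delta[V(z/R)]\le CR^{-2\lambda}\Delta Q_0$. Fix a large $j$ and put
\[
\psi_R(z)=Q_0(z)-\tfrac{a+2}2V(z/R_1)-jV(z/R).
\]
For a fixed large $R_1$ and all large $R$,
\[
\Delta\psi_R\ge\tfrac12\Delta Q_0\ge c|z|^{2\lambda-2},\qquad e^{-\psi_R}\asymp\jb z^{a+2}\jb{z/R}^{2j}e^{-Q_0}.
\]
By \eqref{Hormander} there is $g_R$ with $\bp g_R=v\,\bp\chi_R$ such that $\int|g_R|^2e^{-\psi_R}dA$ is at most a constant times the left side of \eqref{tail}. In particular $\int|zg_R|^2d\mu\to0$.

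The function $f_R=\chi_Rv-g_R$ is entire. By \eqref{local bulk} it lies in $\calS_k$ if $j$ was chosen large enough. The symmetrisation that gave \eqref{commutator} now shows that
\[
0=\sk{f_R}{zv}=\int\chi_R|v|^2|z-\bar z|^2d\mu-2\int g_R(z)\,\bar z\,v(\bar z)(z-\bar z)\,d\mu .
\]
As $R\to\infty$, the first term tends to $\|v\|^2$, and the second tends to $0$ by the Cauchy--Schwarz inequality. Thus $v=0$.
\end{proof}

\subsection{At the wall}

For small $\delta$, the set $\Omega=\D(p,\delta)\setminus\Sigma$ is a Jordan domain with a Dini-smooth corner of opening $\alpha\pi$ at $p$. By Warschawski's theorem \cite[Theorem 3.9]{Pom}, there is a conformal map $\varphi$ of $\Omega$ onto the right half-plane, commuting with conjugation, such that
\begin{equation}\label{conformal}
\varphi(p+\zeta)=(1+o(1))\,\zeta^{1/\alpha},\qquad|\varphi'(p+\zeta)|\asymp|\zeta|^{1/\alpha-1}\qquad(\zeta\to0,\ p+\zeta\in\overline\Omega).
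\end{equation}
The next lemma uses $\varphi$ to improve the rough bound \eqref{rough}. The key point is that, seen from distance $r_N$ of $p$, the far part of $\partial\Omega$ has harmonic measure $\OO(1/N)$.

\begin{lem}\label{Lem_wall C}
At a charged wall point, \textup{(C)} holds for large $m$.
\end{lem}

\begin{proof}
Let $f\in\calP_N$ with $\|f\|=1$, let $z$ lie in a fixed compact set, and put $\eps=\jb z^{-1}$. Below, the $o(1)$ terms are uniform in $f$ and $z$, and the constants $C,c$ do not depend on the compact set once $N$ is large. Note that $Nr_N^2\asymp N^{1-2\alpha}\to0$, so $Q_N\to0$ locally uniformly.

\emph{Case 1: $z+\eps/2\notin W$.} Let $\Omega_N$ be the rescaled copy of $\Omega$, and let $\Gamma_N$ be the rescaled copy of a short symmetric arc of the wall around $p$. Put $\varphi_N(\eta)=r_N^{-1/\alpha}\varphi(p+r_N\eta)$. We parametrise $\partial\Omega_N$ by $\varphi_N(\eta)=i\tau$. By \eqref{conformal}, $\Gamma_N$ corresponds to $|\tau|\le T_N$ with $T_N\asymp N$, and on $\Gamma_N$
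\[
|\im\eta|\asymp|\eta|\asymp|\tau|^\alpha,\qquad|d\eta/d\tau|\asymp|\tau|^{\alpha-1}.
\]
For $t\in[\eps,2\eps]$, the curve $\Gamma_N-t$ lies in the rescaled copy of $\Sigma$, at distance $\asymp\eps$ from the wall. By Fubini's theorem there is such a $t$ for which
\[
\int_{-T_N}^{T_N}X(\tau)\,d\tau\le C\eps^{-a-1},\qquad X(\tau)=|f(\eta-t)|^2e^{-Q_N(\eta-t)}|\tau|^{3\alpha-1}.
\]

The function $L(\eta)=\log|f(\eta-t)|^2-U_N(\eta)$ is subharmonic in $\Omega_N$. On $\Gamma_N$ we have $U_N=Q_N$ and $|Q_N(\eta-t)-Q_N(\eta)|\le CNr_N^2\jb\eta$, so
\begin{equation}\label{boundary}
L\le\log X(\tau)-(3\alpha-1)\log|\tau|+CN^{1-2\alpha}\jb\tau^\alpha\qquad(|\tau|\le T_N).
\end{equation}
For $|\tau|>T_N$ we have $L\le o(N)$, by \eqref{rough} and the continuity of $U$.

We integrate these bounds against the Poisson kernel at $w=\varphi_N(z+t)=(z+t)^{1/\alpha}+o(1)$. Since $\dist(z+t,W)\ge c\eps$ and $|1/\alpha-1|<1$, we have $\re w\ge c\eps^2$. The range $|\tau|>T_N$ has Poisson measure $\OO(1/N)$, so it contributes at most $o(1)$. The last term in \eqref{boundary} also contributes $o(1)$, because
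\[
N^{1-2\alpha}\int_{-T_N}^{T_N}\jb\tau^{\alpha-2}\,d\tau\to0\qquad(\tfrac12<\alpha<2).
\]
The Poisson integral of $\log|\tau|$ over $|\tau|\le T_N$ is $\log|w|+o(1)$. Finally, the Poisson kernel is at most $1/(\pi\re w)$, so Jensen's inequality for $\log(1+X)$ gives
\[
L(z+t)\le\log\Big(1+\frac{C\eps^{-a-1}}{\re w}\Big)-(3\alpha-1)\log|w|+o(1)\le C+C\log\jb z .
\]
As $t\le2/\jb z$ and $1/\alpha<2$, we have $U_N(z+t)\le U_\infty(z)+C$. Hence $|f(z)|^2\le C\jb z^Ce^{U_\infty(z)}$.

\emph{Case 2: $z+\eps/2\in W$.} On $\D(z,c\eps)$ we have $h_N\ge c\eps^{|a|}$, so \eqref{local} gives $|f(z)|^2\le C\jb z^{4+|a|}$. This is the required bound, unless $b>0$ and $\re z<-3$.

\emph{Case 3: $b>0$ and $\re z<-3$.} Here $\alpha=1$. By Appendix~\ref{App_expansion}, $U$ is harmonic in the interior of $\Sigma$ near $p$. We repeat Case~1 with the same function $L$, using the interior of $\Sigma\cap\D(p,\delta)$ and its conformal map in place of $\Omega$ and $\varphi$. Now $w=-(z+t)+o(1)$ has real part at least $\frac12$, and the same estimate follows.
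\end{proof}

\begin{lem}\label{Lem_wall D}
At a charged wall point, \textup{(D)} holds.
\end{lem}

\begin{proof}
Let $v$ and $k$ be as in (D). We first show that $v\in L^2(|z|^2\mu)$. On the part of $W$ where $|\arg(-z)|\ge\theta_0/2$ we have $|z|\le C|z-\bar z|$. On the remaining sector, \eqref{local} gives
\[
|v(z)|^2|z|^2h_\infty(z)\le C|z|^{-2}\int_{\D(z,c|z|)}|v(w)|^2|w-\bar w|^2\,d\mu(w),
\]
and the integral of the right side over the sector is at most $C\|v\|^2$.

Next, for every $j$ there is $e_j\in\calS_j$ with $e_j(0)=1$. If $\alpha=1$, take $e_j(z)=\int e^{tz}\phi(t)\,dt$ with a smooth probability density $\phi$ supported in $(b,1)$. If $\alpha\ne1$, the Mittag-Leffler function $\sum z^n/\Gamma(\alpha n+1)$ lies in $\calS_0$ by its classical asymptotics \cite[Chapter 3]{GKMR}. Its order $1/\alpha$ is not an integer, so it has infinitely many zeros, and we divide out $j$ of them.

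Since $U_\infty$ is homogeneous of degree $1/\alpha$, for large $j$ and $0<\eps<1$ the function
\[
f_\eps(z)=v\big((1-\eps)^\alpha z\big)\,e_j(\eps^\alpha z)
\]
belongs to $\calS_k$. The function $e_j$ is bounded on $W$, and dilations act continuously on $L^2(|z|^2\mu)$ because $\mu$ is homogeneous. So $f_\eps\to v$ in this space as $\eps\to0$. By \eqref{commutator},
\[
0=\lim_{\eps\to0}\sk{f_\eps}{zv}=\sk v{zv}=\|v\|^2.\qedhere
\]
\end{proof}

\subsection{Solution of the limiting equation}

The functions \eqref{kappa hard} and \eqref{kappa corner} are entire, antisymmetric and real on $\R^2$. Fix $x\in\R$ and put $u=\kappa(\cdot,x)$. To verify \eqref{limit equation}, it suffices to show that $u$ lies in $L^2(\mu)$ and in some $\calS_{-j}$, and that $\sk fu=f(x)$ for $f\in\calS_k$ with $k$ large.

\begin{lem}\label{Lem_flat}
If $\alpha=1$, then \eqref{kappa hard} is a skew kernel of $(\mu,U_\infty)$.
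\end{lem}

\begin{proof}
Let $M(t)=\int_{-\infty}^0e^{2t\xi}|\xi|^a\,d\xi=\Gamma(a+1)(2t)^{-a-1}$. Then $u(z)=\int_b^1G(s)e^{sz}ds$, where
\[
\sqrt{M(s)}\,G(s)=\frac1{16}\int_b^1\sgn(s-t)\frac{e^{tx}}{\sqrt{M(t)}}\,dt .
\]
Clearly $u\in\calS_0$, and Plancherel's theorem on vertical lines gives $\int|u|^2d\mu=2\int_b^1G^2M\,ds<\infty$.

By the Paley--Wiener theorem, $f\in\calS_k$ has the form $f(z)=\int F(s)e^{sz}ds$ with $F\in C^{k-2}(\R)$ supported in $[b,1]$. Thus $iyf(\xi+iy)=-\int(F'+\xi F)e^{s(\xi+iy)}ds$. For large $k$, Parseval's identity and an integration by parts give
\[
\sk fu=-8\int_b^1\big(MF'+\tfrac12M'F\big)G\,ds=8\int_b^1\sqrt MF\,(\sqrt MG)'\,ds=\int_b^1F(s)e^{sx}\,ds=f(x).\qedhere
\]
\end{proof}

At a corner the Mellin transform takes the place of the Fourier transform. It turns the skew form into multiplication by $s\calM(s)$, and we invert this by the classical Wiener--Hopf method.

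\begin{lem}\label{Lem_corner}
If $\alpha\neq1$, then \eqref{kappa corner} is a skew kernel of $(\mu,U_\infty)$.
\end{lem}

\begin{proof}
\emph{Step 1: the factorisation.} The real part of the exponent in \eqref{Psi} is the Poisson integral of $-\frac12\log\mathfrak m$. So the exponential factor is bounded above and below in modulus and is continuous on $\re s\ge0$. Its modulus at $s=i\xi$ is $\mathfrak m(\xi)^{-1/2}$. Put $\Lambda(s)=\Gamma(\gamma-s)\Psi(s)$ and $\gamma_n=\gamma+n$. Since $|\Gamma(\frac12+i\xi)|^2=\pi/\cosh\pi\xi$, the definition \eqref{symbol} gives
\begin{equation}\label{WH}
\Lambda(s)\Lambda(-s)\calM(s)=1\qquad(s\in i\R).
\end{equation}
By the reflection formula and Stirling's formula,
\begin{equation}\label{Lambda}
|\Lambda(s)|\le C|s|^{\gamma-\frac12}\Big(\frac e{\alpha|s|}\Big)^{\alpha\re s}e^{-\theta_0|\im s|}
\end{equation}
if $\re s\ge0$, $|s|\ge1$ and $s$ is at distance at least $\frac14$ from the poles $\gamma_n$.

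\emph{Step 2: the size of $u$.} Expanding \eqref{kappa corner} gives $u(z)=\sum_n\Psi(\gamma_n)G(\gamma_n)z^n/n!$, where
\begin{equation}\label{G}
G(s)=\frac\pi8\sum_{j=0}^\infty\Psi(\gamma_j)\frac{x^j}{j!}\,\frac{s-\gamma_j}{s\gamma_j(s+\gamma_j)} .
\end{equation}
The function $sG(s)$ is bounded on $\re s\ge0$. Since $\gamma>1$, closing the contour to the right with the help of \eqref{Lambda} shows that
\begin{equation}\label{Barnes}
u(z)=\frac1{2\pi i}\int_{\re s=1/2}\Lambda(s)G(s)(-z)^{s-\gamma}\,ds\qquad(|\arg(-z)|<\theta_0).
\end{equation}
We apply Plancherel's theorem on each ray and use $\int e^{-2\theta\xi}\omega(\theta)\,d\theta\le C\jb\xi^{-a-1}e^{2\theta_0|\xi|}$. This gives
\[
\int|u|^2d\mu=\frac1{2\pi^2}\int_\R|(\Lambda G)(\tfrac12+i\xi)|^2\int_{-\theta_0}^{\theta_0}e^{-2\theta\xi}\omega(\theta)\,d\theta\,d\xi\le C\int_\R\jb\xi^{-1-\alpha}d\xi<\infty .
\]

Now move the line in \eqref{Barnes} past finitely many poles, so far to the right that by \eqref{Lambda} the integral converges absolutely on the closed wedge. This shows that $u$ has polynomial growth on $W$. The Taylor coefficients of $u$ are $\OO(n^C/\Gamma(\alpha n+1))$, so $|u(z)|\le C\jb z^Ce^{|z|^{1/\alpha}}$ on $\C$. For large $l$, the function $u(z)e^{-z^{1/\alpha}}(1+z^{1/\alpha})^{-l}$ is therefore bounded on the sides of the two sectors $0\le\pm\arg z\le\alpha\pi/2$, and it has order at most $1/\alpha<2/\alpha$ inside them. By the Phragm\'en--Lindel\"of principle it is bounded there. Hence $u\in\calS_{-j}$ for some $j$.

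\emph{Step 3: test functions.} Let $f\in\calS_k$ with $k$ large, and put
\[
\hat f(s)=\int_0^\infty f(-r)\,r^{\gamma-s-1}\,dr,\qquad J(s)=\frac1{2\pi i}\int f(z)\,z^{\gamma-s-1}\,dz .
\]
The second integral is over a Hankel contour around the negative axis. The function $\hat f$ is holomorphic for $\gamma-k<\re s<\gamma$, and $J$ is holomorphic for $\re s>\gamma-k$. We have $J(\gamma_n)=f^{(n)}(0)/n!$, and collapsing the contour gives
\begin{equation}\label{collapse}
\hat f(s)=\Gamma(\gamma-s)\,\Gamma(1+s-\gamma)\,J(s).
\end{equation}

To estimate $J$ for $\re s\ge-1$, put $\beta=\alpha(s-\gamma+k)-1$, so that $\re\beta\ge1$. We deform the contour to the image of the line $\re w=\re\beta$ under $w\mapsto w^\alpha$. This is allowed because $f=\OO(|z|^{-k})$ between the two contours. On this line $|f(w^\alpha)|\le C|w|^{-\alpha k}|e^w|$, and $|e^ww^{-\beta}|$ is largest at $w=\beta$. Therefore
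\begin{equation}\label{J}
|J(s)|\le C\int_{\re w=\re\beta}|e^ww^{-\beta}|\,\frac{|dw|}{|w|^2}\le C|e^\beta\beta^{-\beta}|\le\frac C{|\Gamma(\beta+\frac12)|}.
\end{equation}

By \eqref{collapse}, the quotient $F=\hat f/\Lambda$ equals $\Gamma(1+s-\gamma)J(s)/\Psi(s)$. The first expression is regular for $\re s<\gamma$ and the second for $\re s>\gamma-1$. So $F$ is holomorphic on $\re s>0$ and continuous up to the boundary. For large $k$, \eqref{J} gives
\begin{equation}\label{F}
F(s)=\OO(\jb s^{-2})\quad(\re s\ge0),\qquad\Psi(\gamma_n)F(\gamma_n)=f^{(n)}(0).
\end{equation}
It also shows that $\hat f(s)e^{\theta_0|\im s|}$ decays on $-\frac12\le\re s\le0$ like any prescribed power of $|s|$, provided $k$ is large enough.

\emph{Step 4: the pairing.} In the coordinates $z=-re^{i\theta}$,
\[
\sk fu=-\frac{4i}\pi\int_{-\theta_0}^{\theta_0}\sin\theta\,\omega(\theta)\int_0^\infty f(-re^{i\theta})\,u(-re^{-i\theta})\,r^{2\gamma-1}\,dr\,d\theta .
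\]
Rotating the ray gives $\int_0^\infty f(-re^{i\theta})r^{\gamma+s-1}dr=e^{-i\theta(\gamma+s)}\hat f(-s)$. We insert \eqref{Barnes} and integrate in $r$ and then in $\theta$, which yields
\[
\sk fu=-\frac4\pi\cdot\frac1{2\pi i}\int_{\re s=1/2}sG(s)\,\Lambda(s)\,\hat f(-s)\,\calM(s)\,ds .
\]
The interchanges are justified by \eqref{Lambda} and the decay of $\hat f$. The same bounds allow us to move the line to $i\R$, where by \eqref{WH} the integrand is $sG(s)F(-s)$. We insert \eqref{G} and close the contour to the left in each term. The only pole of the $j$-th term is $s=-\gamma_j$, and there $\frac{s-\gamma_j}{\gamma_j(s+\gamma_j)}F(-s)$ has residue $-2F(\gamma_j)$. By \eqref{F},
\[
\sk fu=\sum_{j=0}^\infty\Psi(\gamma_j)F(\gamma_j)\frac{x^j}{j!}=f(x).\qedhere
\]
\end{proof}

\begin{rmk*}
For $\alpha=1$, a beta integral \cite[Eq.~(5.12.5)]{NIST} gives $\mathfrak m\equiv2^{-a}\pi\Gamma(a+1)$. Then $E(z)=\mathfrak m^{-1/2}e^z$, and \eqref{kappa corner} reduces to \eqref{kappa hard} with $b=0$.
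\end{rmk*}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{Thm_main}]
By Lemmas~\ref{Lem_weights}--\ref{Lem_wall D}, conditions (A)--(D) hold. So by Theorem~\ref{Thm_locality}, $\kappa_N$ converges to the unique skew kernel of $(\mu,U_\infty)$. At a wall point this kernel is identified by Lemmas~\ref{Lem_flat} and \ref{Lem_corner}.

At a spectral singularity, the pair $(\mu,U_\infty)$ depends only on $Q_0$ and $a$. If $Q_0=|z|^{2\lambda}$, we may therefore compute the limit in the model $\Sigma=\C$, $Q=|\zeta|^{2\lambda}$, $h=|\zeta|^a$, $p=0$. There $\mu_N=\mu$ and $\sk{z^j}{z^k}=2c_k\delta_{k,j+1}-2c_j\delta_{j,k+1}$. As in \cite{AEP,ABK}, the polynomials
\[
q_{2k}(z)=\sum_{l=0}^kz^{2l}\prod_{j=l+1}^k\frac{c_{2j}}{c_{2j-1}},\qquad q_{2k+1}(z)=z^{2k+1}
\]
are skew-orthogonal, with $\sk{q_{2k}}{q_{2k+1}}=2c_{2k+1}$. Hence $\kappa_N$ is the sum of the terms of \eqref{kappa ML} with $k<N$.

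Finally, by Hadamard's inequality the Pfaffian in \eqref{Pfaffian} is at most $C^kk^{k/2}$ on a given compact set. Since $h_N\to h_\infty$ in $L^1_{\mathrm{loc}}$, dominated convergence applies to the expansion of the Laplace functional in correlation functions. This gives convergence in law.
\end{proof}

\appendix

\section{Some potential theoretic estimates}\label{Appendix}

\subsection{Proof of Lemma~\ref{Lem_expansion}}\label{App_expansion}

By symmetry $\partial_yQ(p)=0$, so $Q-\re H=\OO(|\zeta-p|^2)$.

We begin outside $\Sigma$. The function $Y=(U-\re H)\circ\varphi^{-1}$ is bounded and harmonic in the right half-plane. Since $U=Q$ on the wall near $p$, \eqref{conformal} gives $Y(i\tau)=\OO(|\tau|^{2\alpha})$. In the Poisson integral for $Y(w)$, the range $|\tau|\le2|w|$ contributes $\OO(|w|^{2\alpha})$. As $2\alpha>1$, dominated convergence on the remaining range gives
\[
Y(w)=A\re w+o(|w|),\qquad A=\frac1\pi\int_\R\frac{Y(i\tau)}{\tau^2}\,d\tau .
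\]
Hence $(U-\re H)(p+\zeta)=A\re\zeta^{1/\alpha}+o(|\zeta|^{1/\alpha})$ on $\overline\Omega$.

Inside $\Sigma$ we consider $Z=Q-U\ge0$, which vanishes on the wall near $p$. Let $\zeta\in S$ be an interior point of $\Sigma$ close to $p$. Since $U\le Q$ with equality at $\zeta$, the mean of $U-U(\zeta)$ over a small circle of radius $\rho$ about $\zeta$ is at most $C\rho^2$. Jensen's formula gives $\sigma(\D(\zeta,\rho/2))\le C\rho^2$. So $\sigma$ has a bounded density in the interior of $\Sigma$ near $p$, and $\Delta Z$ is bounded there. There are three cases.
\begin{itemize}
\item If $\alpha<1$, then $Z=0$ near $p$ by assumption.
\item If $\alpha>1$, take a small disc $\D(\zeta_0,\rho_0)$ whose closure meets $\Sigma$ only at $p$. Comparison with a large multiple of $\rho_0^{-2}-|\zeta-\zeta_0|^{-2}$ gives $Z=\OO(|\zeta-p|)=o(|\zeta-p|^{1/\alpha})$.
\item If $\alpha=1$, the wall is $C^2$, so $Z$ is $C^1$ up to the wall near $p$ \cite[Chapter 9]{GT}. Thus $Z(p+\zeta)=-B\re\zeta+o(|\zeta|)$ with $B\ge0$. If $B>0$, then $Z>0$ in the interior of $\Sigma$ near $p$, and so $U$ is harmonic there.
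\end{itemize}
In the region between the wall and $p+\partial W$, both expressions in \eqref{expansion} are $o(|\zeta|^{1/\alpha})$. This proves \eqref{expansion}.

The subharmonic functions $\rho^{-1/\alpha}(U-\re H)(p+\rho z)$ therefore converge locally uniformly as $\rho\to0$, and their Riesz measures converge vaguely. We have $d\sigma=\frac12\Delta U\,dA$. For the limit function, the corresponding measure lives on $\partial W$, and its linear density is $1/(8\pi)$ times the jump of the normal derivative. It gives mass $(A-B)/(4\pi)$ to the unit disc. This proves the last assertion of the lemma, and also that $A\ge B$.

\subsection{Proof of Lemma~\ref{Lem_weights}}\label{App_weights}

Let $d=1/\alpha$ at a wall point and $d=2\lambda$ at a spectral singularity, so that $Nr_N^d$ is constant. Condition (A) follows from Lemma~\ref{Lem_expansion} in the first case, and from $U=Q$ near $p$ in the second. The measure $\Delta U_\infty$ is non-zero and homogeneous of positive degree, so it has infinite mass.

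The functions $h_N$ converge to $h_\infty$ almost everywhere. They are uniformly integrable on compact sets. At the wall this holds because $a>-1$ and the distance to the wall is comparable to the horizontal distance. Hence $h_N\to h_\infty$ in $L^1_{\mathrm{loc}}$.

For (B), we claim that for large $m$,
\begin{equation}\label{star}
U_N^*(z)\le Q_N(z)+C\qquad(\zeta=p+r_Nz\in\Sigma).
\end{equation}
Choose $R_0$ with $S\cup\{p\}\subset\D(0,R_0/2)$, and note that $N\le C\jb z^d$ when $\zeta$ stays away from $p$. For $|\zeta|>R_0$, the gradient of $U_N$ near $z$ is at most $C\jb z^{d+\deg H}$, so \eqref{star} follows from $U_N\le Q_N$.

Now let $|\zeta|\le R_0$. By the hypotheses at $p$ and the H\"older continuity of $Q$, there is $\eta>0$ such that
\[
|U_N(z')|+|Q_N(z)|\le C\jb z^d,\qquad|Q_N(z')-Q_N(z)|\le C\jb z^d|z'-z|^\eta\qquad(|z'-z|\le1),
\]
where the second bound is for $p+r_Nz'\in\Sigma$. Since $\partial\Sigma$ is locally Lipschitz, $z$ is an endpoint of a segment $I$ of length $\rho=\jb z^{-m/2}$ in the rescaled copy of $\Sigma$. On $I$ we have $U_N\le Q_N(z)+C\jb z^d\rho^\eta$. In the slit disc $\D(z,\rho)\setminus I$, the circle has harmonic measure $\OO(\rho^{1/2})$ at the points of $\D(z,\rho^2)$. By subharmonicity,
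\[
U_N^*(z)\le Q_N(z)+C\jb z^d(\rho^\eta+\rho^{1/2}),
\]
which proves \eqref{star} for large $m$. Consequently,
\[
\int e^{U_N^*}\jb z^{-m}d\mu_N\le Cr_N^{-a-2}\int_\Sigma\Big\langle\frac{\zeta-p}{r_N}\Big\rangle^{-m}h(\zeta)\,dA(\zeta).
\]
The right side is bounded for large $m$. Indeed, $\int_{\Sigma\cap\D(p,\rho)}h\,dA\le C\rho^{a+2}$ for small $\rho$, and $\jb\zeta^{-m}h$ is integrable.

It remains to prove \eqref{rough}. Let $f(z)=e^{H_N(z)}P(p+r_Nz)$ with $\|f\|\le1$, so that
\[
\int_\Sigma|P|^2|\zeta-\bar\zeta|^2he^{-NQ}\,dA\le r_N^{a+4}\le C .
\]
Fix $\eps\in(0,\frac14)$. Each $\zeta\in S$ is the vertex of a truncated cone in $\Sigma$, of fixed shape and height $l$, on which $Q$ varies by at most $\eps$. Let $I$ be the part of its axis at distance between $\eps l$ and $l/2$ from $\zeta$. These segments lie in a fixed compact subset of the interior of $\Sigma$. We apply \eqref{Jensen} on discs of a fixed small radius, with $\varrho(w)=|w-\bar w|^2h(w)$. This gives $|P|^2\le C_\eps e^{N(Q(\zeta)+\eps)}$ on $I$.

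The Bernstein--Walsh inequality for a segment gives $|P(\zeta)|^2\le e^{C\sqrt\eps N}\max_I|P|^2$ with an absolute constant $C$. As $\eps$ is arbitrary, $|P|^2\le e^{NQ+o(N)}$ on $S$, uniformly in $f$. By the weighted Bernstein--Walsh inequality \cite[Theorem III.2.1]{ST}, a polynomial of degree at most $2N$ with $|P|^2\le e^{NQ}$ on $S$ satisfies $|P|^2\le e^{NU}$ on $\C$. This proves \eqref{rough}.

\begin{thebibliography}{99}

\bibitem{ABK} G.~Akemann, S.-S.~Byun and N.-G.~Kang, \emph{Scaling limits of planar symplectic ensembles}, SIGMA \textbf{18} (2022), 007.

\bibitem{AEP} G.~Akemann, M.~Ebke and I.~Parra, \emph{Skew-orthogonal polynomials in the complex plane and their Bergman-like kernels}, arXiv:2103.12114.

\bibitem{ACC} Y.~Ameur, C.~Charlier and J.~Cronvall, \emph{Random normal matrices: eigenvalue correlations near a hard wall}, J. Stat. Phys. \textbf{191} (2024), 98.

\bibitem{AHM} Y.~Ameur, H.~Hedenmalm and N.~Makarov, \emph{Fluctuations of eigenvalues of random normal matrices}, Duke Math. J. \textbf{159} (2011), 31--81.

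\bibitem{AKM} Y.~Ameur, N.-G.~Kang and N.~Makarov, \emph{Rescaling Ward identities in the random normal matrix model}, arXiv:1410.4132.

\bibitem{AKS} Y.~Ameur, N.-G.~Kang and S.-M.~Seo, \emph{The random normal matrix model: insertion of a point charge}, arXiv:1804.08587.

\bibitem{AS} Y.~Ameur and S.-M.~Seo, \emph{On bulk singularities in the random normal matrix model}, arXiv:1603.06761.

\bibitem{AAL} C.~Atacan, N.~Ayg\"un and Y.-W.~Lee, \emph{Scaling limits for products of induced symplectic Ginibre matrices}, arXiv:2611.25885.

\bibitem{BC} F.~Benaych-Georges and F.~Chapon, \emph{Random right eigenvalues of Gaussian quaternionic matrices}, Random Matrices Theory Appl. \textbf{1} (2012), 1150009.

\bibitem{BE} S.-S.~Byun and M.~Ebke, \emph{Universal scaling limits of the symplectic elliptic Ginibre ensemble}, arXiv:2108.05541.

\bibitem{BES} S.-S.~Byun, M.~Ebke and S.-M.~Seo, \emph{Wronskian structures of planar symplectic ensembles}, arXiv:2110.12196.

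\bibitem{BF} S.-S.~Byun and P.~J.~Forrester, \emph{Spherical induced ensembles with symplectic symmetry}, SIGMA \textbf{19} (2023), 033.

\bibitem{BN} S.-S.~Byun and K.~Noda, \emph{Scaling limits of complex and symplectic non-Hermitian Wishart ensembles}, arXiv:2402.18257.

\bibitem{CL} C.~Charlier and J.~Lenells, \emph{Balayage of measures: behavior near a corner}, arXiv:2403.02964.

\bibitem{CW} J.~Cronvall and A.~Wennman, \emph{A direct approach to soft and hard edge universality for random normal matrices}, arXiv:2511.18628.

\bibitem{GT} D.~Gilbarg and N.~S.~Trudinger, \emph{Elliptic partial differential equations of second order}, 2nd ed., Springer, 1983.

\bibitem{Gin} J.~Ginibre, \emph{Statistical ensembles of complex, quaternion, and real matrices}, J. Math. Phys. \textbf{6} (1965), 440--449.

\bibitem{GKMR} R.~Gorenflo, A.~A.~Kilbas, F.~Mainardi and S.~V.~Rogosin, \emph{Mittag-Leffler functions, related topics and applications}, Springer, 2014.

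\bibitem{HW} H.~Hedenmalm and A.~Wennman, \emph{Planar orthogonal polynomials and boundary universality in the random normal matrix model}, Acta Math. \textbf{227} (2021), 309--406.

\bibitem{Hor} L.~H\"ormander, \emph{An introduction to complex analysis in several variables}, 3rd ed., North-Holland, 1990.

\bibitem{JV} K.~Johansson and F.~Viklund, \emph{Coulomb gas and the Grunsky operator on a Jordan domain with corners}, arXiv:2309.00308.

\bibitem{Kan} E.~Kanzieper, \emph{Eigenvalue correlations in non-Hermitean symplectic random matrices}, J. Phys. A \textbf{35} (2002), 6631--6644.

\bibitem{KL} B.~A.~Khoruzhenko and S.~Lysychkin, \emph{Truncations of random symplectic unitary matrices}, arXiv:2111.02381.

\bibitem{Lub} D.~S.~Lubinsky, \emph{Universality limits in the bulk for arbitrary measures on compact sets}, J. Anal. Math. \textbf{106} (2008), 373--394.

\bibitem{Mou} E.~Mourre, \emph{Absence of singular continuous spectrum for certain self-adjoint operators}, Comm. Math. Phys. \textbf{78} (1981), 391--408.

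\bibitem{NIST} F.~W.~J.~Olver, D.~W.~Lozier, R.~F.~Boisvert and C.~W.~Clark (eds.), \emph{NIST handbook of mathematical functions}, Cambridge University Press, 2010.

\bibitem{Pom} Ch.~Pommerenke, \emph{Boundary behaviour of conformal maps}, Springer, 1992.

\bibitem{ST} E.~B.~Saff and V.~Totik, \emph{Logarithmic potentials with external fields}, Springer, 1997.

\bibitem{Seo} S.-M.~Seo, \emph{Edge behavior of two-dimensional Coulomb gases near a hard wall}, arXiv:2010.08818.

\bibitem{Sic} J.~Siciak, \emph{Separately analytic functions and envelopes of holomorphy of some lower dimensional subsets of $\C^n$}, Ann. Polon. Math. \textbf{22} (1969), 145--171.

\end{thebibliography}

\end{document}
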